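\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[capitalise,noabbrev]{cleveref}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tr}{\operatorname{tr}}

\title{Inertia, nodal domain, and the Berezin--Li--Yau constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the Dirichlet eigenvalues of every open set $\Omega\subset\R^2$ of finite area satisfy $\lambda_k|\Omega|\geq \pi j^2(k+1)/2$, where $j$ is the first positive zero of the Bessel function $J_0$. This raises the Berezin--Li--Yau constant from $2\pi\approx 6.28$ to $\pi j^2/2\approx 9.08$, toward the value $4\pi$ conjectured by P\'olya. The proof counts the negative eigenvalues of congruent quotient matrices and charges each of them to two nodal domains. A separate argument shows that the Berezin--Li--Yau constant is not optimal in any dimension.
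\end{abstract}

\medskip

\noindent{\bf AMS subject classifications:}
15A18, 35B05, 35P15, 49Q10.

\section{Introduction}

Let $\Omega\subset\R^d$, $d\geq 2$, be a nonempty open set of finite measure $|\Omega|$, and let $\lambda_1\leq\lambda_2\leq\cdots$ be the eigenvalues of its Dirichlet Laplacian. If only $|\Omega|$ is known, how small can $\lambda_k$ be? In terms of inertia, how many negative directions can the form $\int_\Omega(|\nabla f|^2-\lambda f^2)$ have? Let $\omega_d$ be the volume of the unit ball, and let $C_d$ be the least constant such that
\begin{equation}
\label{eq:cd}
    k\leq C_d\,\frac{\omega_d}{(2\pi)^d}\,|\Omega|\,\lambda_k^{d/2}
\end{equation}
for all $\Omega$ and all $k$. Weyl's law gives $C_d\geq 1$, and P\'olya's conjecture states that $C_d=1$. In the plane the conjecture reads
\begin{equation}
\label{eq:polya}
    \lambda_k|\Omega|\geq 4\pi k.
\end{equation}

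P\'olya \cite{Polya61} proved \eqref{eq:polya} for tiling domains. The conjecture is also known for certain products \cite{Laptev97} and for balls \cite{FLPS23}. For an arbitrary plane open set it is known when $k=1,2$, by the Faber--Krahn and Krahn--Szeg\H{o} inequalities
\begin{equation}
\label{eq:fkks}
    \lambda_1|\Omega|\geq\pi j^2 \text{ and } \lambda_2|\Omega|\geq 2\pi j^2;
\end{equation}
see \cite{Henrot06}. Here $j=2.4048\ldots$ is the first positive zero of $J_0$.

For arbitrary $\Omega$ and $k$, Berezin \cite{Berezin72} and Li and Yau \cite{LY83} obtained
\begin{equation}
\label{eq:bly}
    C_d\leq\Bigl(1+\frac2d\Bigr)^{d/2},
\end{equation}
which in the plane is $\lambda_k|\Omega|\geq 2\pi k$. Their inequality for sums of eigenvalues has been refined by lower order terms that depend on the shape of $\Omega$; see, e.g., \cite{Melas03,KVW09,JL26}, and see \cite{FLW23} for an account of the subject. These terms do not lower $C_d$, and to our knowledge it has remained open whether \eqref{eq:bly} can be improved. Frank, Loss, and Weidl \cite{FLW09} showed that the factor $2$ in the plane is optimal once a constant magnetic field is allowed. An improvement must therefore use a property that magnetic operators lack.

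Nodal domains provide such a property. Lin \cite{Lin26} recently organized the discrete nodal domain theorems around the congruent quotient matrix $S^\top MS$, where the columns of $S$ are pieces of an eigenvector and the inertia of $S^\top MS$ is compared with that of $M$. In general, this comparison bounds the number of nodal domains by the number of negative directions. On a tree, Fiedler's theorem \cite{Fiedler75} makes the relation reversible. We borrow Lin's terminology, and our argument loosely resembles the tree case: we cut the plane into strips narrow enough to behave like paths, so that each negative direction has to be paid for by the area of nodal domains. The result, \cref{thm:main}, is
\begin{equation}
\label{eq:main}
    \lambda_k|\Omega|\geq\frac{\pi j^2}{2}\,(k+1)
\end{equation}
for every plane open set of finite area and every $k$. In particular, $C_2\leq 8/j^2<1.384$. We also show that \eqref{eq:bly} is strict for every $d$. P\'olya's conjecture itself is not proved here.

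Several other ingredients have classical sources. Cutting a region into cells of equal mass goes back to Birman and Solomyak \cite{BS67} and Rozenblum \cite{Rozenblum72}. Applying the Faber--Krahn inequality to nodal domains is the method of Krahn and of Pleijel \cite{Pleijel56}. Disjoint copies of a domain are used as in \cite{CE14}, and plane waves serve as test functions as in \cite{Friedlander91}.

\cref{sec:inertia} collects the facts on inertia and the cited results that we need. \cref{sec:torus} proves a Faber--Krahn inequality on a flat torus by means of a $2\times 2$ congruent quotient matrix. In \cref{sec:strip}, this inequality is combined with nodal domains to give a sharp bound for the inertia on a strip. We deduce \eqref{eq:main} in \cref{sec:plane} and treat general $d$ in \cref{sec:higher}. Some open questions are listed in \cref{sec:conclusion}.

We end the introduction with notation. Points of the plane are written $(x,y)$, and functions are real valued unless stated otherwise. We write $f^+=\max\{f,0\}$ and $f^-=(-f)^+$. The number of negative eigenvalues of a real symmetric matrix $B$ is $n_-(B)$. For an open subset $D$ of the plane or of a flat torus, $\lambda_1(D)$ is its first Dirichlet eigenvalue. For a measurable set $R$, put
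\[
    Q_R(f,g)=\int_R(\nabla f\cdot\nabla g-fg) \text{ and } Q_R(f)=Q_R(f,f).
\]
Thus the spectral parameter is normalized to $1$.

\section{Inertia and preliminary tools}
\label{sec:inertia}

\begin{definition}
Let $Q$ be a symmetric bilinear form on a real vector space $X$, and let $S=(f_1,\ldots,f_s)$ be a list of vectors in $X$. The \emph{congruent quotient matrix} of $Q$ with respect to $S$ is the $s\times s$ matrix
\[
    Q[S]=\begin{bmatrix}Q(f_i,f_l)\end{bmatrix}.
\]
We write $n_-(Q;X)$ for the supremum of the dimensions of the subspaces of $X$ on which $Q$ is negative definite.
\end{definition}

The next lemma is \cite[Lemma~2.1(1)]{Lin26}, stated for forms. The list need not be linearly independent.

\begin{lemma}
\label{lem:quotient}
For every list $S$ in $X$, we have $n_-(Q[S])\leq n_-(Q;X)$.
\end{lemma}
\begin{proof}
On a subspace of $\R^s$ where $Q[S]$ is negative definite, the map $c\mapsto\sum c_if_i$ is injective, and $Q$ is negative definite on its image.
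\end{proof}

When a region is cut into parts, its congruent quotient matrix splits into a sum. The following lemma says that cutting loses no negative direction, and that a suitable cut gains one.

\begin{lemma}
\label{lem:split}
The following hold for real symmetric $k\times k$ matrices, $k\geq 1$.
\begin{enumerate}[label={\rm(\arabic*)}]
\item $n_-(B_1+\cdots+B_r)\leq n_-(B_1)+\cdots+n_-(B_r)$.
\item Let $B$ be negative definite, and let $B(t)$, $t_0\leq t\leq t_1$, be a continuous path from the zero matrix to $B$. Then there is a $t$ such that
\[
    n_-(B(t))+n_-(B-B(t))\geq k+1.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Each $B_i$ is positive semidefinite on a subspace of codimension $n_-(B_i)$, and the sum is positive semidefinite on the intersection of these subspaces. This gives (1).

By (1), the sum in (2) is at least $k$ for all $t$. Suppose it always equals $k$. Both summands are lower semicontinuous in $t$, so both are continuous. Being integer valued, they are constant. However, $n_-(B(t_0))=0$ and $n_-(B(t_1))=k$.
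\end{proof}

Besides the Faber--Krahn inequality in \eqref{eq:fkks}, we use one result from shape optimization. It is the two-dimensional case of the existence and regularity theorems of Lamboley and Sicbaldi for compact connected manifolds.

\begin{proposition}[Lamboley and Sicbaldi~\cite{LS20}]
\label{prop:ls}
Let $T$ be a flat two-dimensional torus and $0<m<|T|$. Among the open subsets of $T$ of area $m$, there is a set $D$ that minimizes $\lambda_1$ and is the interior of a smooth compact surface with boundary.
\end{proposition}

We call such a set \emph{optimal}. If an optimal set $D$ is connected, then Hadamard's formula shows that its first eigenfunction has a constant normal derivative on $\partial D$; see, e.g., \cite{Henrot06,HP18}.

\section{Faber--Krahn inequality on a flat torus}
\label{sec:torus}

Throughout this section,
\[
    T=(\R/2L\Z)\times(\R/2\pi\Z) \text{ with } L\geq\pi.
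\]
Every closed geodesic of $T$ has length at least $2\pi$. The functions $\cos y$ and $\sin y$ are defined on $T$ and solve $\Delta v+v=0$. We will show that a subset of $T$ with first eigenvalue $1$ has at least the area of a disk of radius $j$. Symmetrization does not give this directly, since for $L=\pi$ a disk is isoperimetric in $T$ only up to area $4\pi<\pi j^2$.

For a smooth domain $D\subset T$, let $\nu$ be the outer unit normal, and let $\kappa$ be the curvature of $\partial D$, taken positive for a disk. Define
\[
    J(v,w)=Q_D(v,w)+\int_{\partial D}\kappa vw
    \text{ and }
    H=\Bigl\{v\in C^\infty(T):\int_{\partial D}v=0\Bigr\}.
\]
The next lemma is a form of the classical second variation inequality; compare \cite{HP18}. We include a direct proof.

\begin{lemma}
\label{lem:second}
Let $D\subset T$ be a connected optimal set with $\lambda_1(D)=1$. Then $J$ is positive semidefinite on $H$.
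\end{lemma}
\begin{proof}
Let $u>0$ be the first eigenfunction, normalized so that $\partial_\nu u=-1$ on $\partial D$. Extend $u$ smoothly to a small neighborhood $U$ of $\overline D$, so that $u<0$ on $\overline U\setminus\overline D$. Near $\partial D$ we use normal coordinates $p+\tau\nu(p)$, $p\in\partial D$. In these coordinates the area element is $(1+\kappa\tau)\,d\tau\,dp$.

Fix $v\in H$. For small real numbers $\varepsilon$ and $c$, put
\[
    h=\varepsilon v+c,\quad w=u+h,\quad\text{and}\quad D'=\{z\in U:w(z)>0\}.
\]
The boundary of $D'$ is a graph $\tau=s(p)$ with $s=h+O(\varepsilon^2+c^2)$. Hence
\[
    |D'|=|D|+c\,|\partial D|+O(\varepsilon^2+c^2),
\]
and the intermediate value theorem provides $c=O(\varepsilon^2)$ with $|D'|=|D|$. For this $c$, optimality gives $\lambda_1(D')\geq 1$. Since $w$ vanishes on $\partial D'$,
\begin{equation}
\label{eq:compare}
\begin{aligned}
    0&\leq Q_{D'}(w)+|D'|-|D|\\
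    &=Q_D(w)+\int_{\partial D}\int_0^{s}\bigl(|\nabla w|^2-w^2+1\bigr)(1+\kappa\tau)\,d\tau\,dp.
\end{aligned}
\end{equation}

By Green's formula, $Q_D(u)=0$ and $Q_D(u,h)=-\int_{\partial D}h$. Thus
\[
    Q_D(w)=Q_D(h)-2\int_{\partial D}h.
\]
For $\tau$ between $0$ and $s$, the quantities $w$, $1+\partial_\tau w$, and the tangential derivative of $w$ are all $O(\varepsilon)$. Therefore,
\[
    |\nabla w|^2-w^2+1=-2\,\partial_\tau w+O(\varepsilon^2).
\]
As $w=h$ at $\tau=0$ and $w=0$ at $\tau=s$, the inner integral in \eqref{eq:compare} equals
\[
    2h+\kappa s^2+O(\varepsilon^3)=2h+\kappa h^2+O(\varepsilon^3).
\]
Now \eqref{eq:compare} becomes $0\leq J(h,h)+O(\varepsilon^3)=\varepsilon^2J(v,v)+O(\varepsilon^3)$, so $J(v,v)\geq 0$.
\end{proof}

We next take the congruent quotient matrix of $J$ with respect to two plane waves. Its trace turns out to be a topological invariant.

\begin{lemma}
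\label{lem:shape}
Let $D\subset T$ be a connected optimal set with $\lambda_1(D)=1$. Then $D$ is simply connected, or $D$ is a flat annulus bounded by two closed geodesics.
\end{lemma}
\begin{proof}
Let $S=(\cos y,\sin y)$, and let $u$ be as in the previous proof. Each member $v$ of $S$ solves the same equation as $u$, so
\[
    \int_{\partial D}v=-\int_{\partial D}v\,\partial_\nu u=-\int_{\partial D}u\,\partial_\nu v=0.
\]
Thus $S$ is a list in $H$, and $J[S]$ is positive semidefinite by \cref{lem:quotient,lem:second}. The identity $\cos^2y+\sin^2y=1$ and the Gauss--Bonnet theorem give
\[
    \tr J[S]=\int_D(1-1)+\int_{\partial D}\kappa=2\pi\chi(D).
\]
Hence $\chi(D)\geq 0$. Since $D$ is connected and orientable and has nonempty boundary, it is a topological disk or an annulus.

Suppose $D$ is an annulus. Then $\tr J[S]=0$, so $J[S]$ is the zero matrix. By the Cauchy--Schwarz inequality for $J$ on $H$, both members of $S$ are $J$-orthogonal to all of $H$. In complex notation, Green's formula turns this into
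\[
    \int_{\partial D}(\partial_\nu e^{\ii y}+\kappa e^{\ii y})\,v=0 \text{ for all } v\in H.
\]
So $\partial_\nu e^{\ii y}+\kappa e^{\ii y}$ equals a constant $\gamma\in\mathbb{C}$ on $\partial D$.

Parametrize $\partial D$ by arc length with $D$ on the left, and write $\nu=(\cos\alpha,\sin\alpha)$. The unit tangent is $(-\sin\alpha,\cos\alpha)$, so $y'=\cos\alpha$ and $\alpha'=\kappa$. We have shown that
\[
    \kappa+\ii\sin\alpha=\gamma e^{-\ii y}.
\]
Differentiating the imaginary part gives
\[
    \kappa\cos\alpha=-y'\operatorname{Re}(\gamma e^{-\ii y})=-\kappa\cos\alpha.
\]
Therefore $(\sin\alpha)'=\kappa\cos\alpha=0$. By continuity, $\alpha$ is constant on each component of $\partial D$, so each component is a closed geodesic.
\end{proof}

\begin{theorem}
\label{thm:torus}
Let $f\in H^1(T)$ be nonzero with $Q_T(f)\leq 0$. Then $|\{f\neq 0\}|\geq\pi j^2$.
\end{theorem}
\begin{proof}
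Let $m$ be the infimum of $|\{f\neq 0\}|$ over all such $f$. A minimizing sequence of $L^2$-norm $1$ is bounded in $H^1(T)$, so a subsequence converges weakly in $H^1$, strongly in $L^2$, and almost everywhere. By lower semicontinuity and Fatou's lemma, its limit $f$ attains the infimum. In particular, $m>0$. Replacing $f$ by $|f|$, we assume $f\geq 0$.

Suppose $m<\pi j^2$. Then $m<4\pi^2\leq|T|$, and \cref{prop:ls} gives an optimal set $D$ of area $m$. We claim that $\lambda_1(D)=1$.

If $\lambda_1(D)<1$, then $Q_T(g)<0$ for some $g\in C_c^\infty(D)$. The support of $g$ has area less than $m$, which is impossible. Hence $\lambda_1(D)\geq 1$.

For the reverse inequality, note that $|\{0<f<t\}|>0$ for every $t>0$. Otherwise $\min\{f,t\}$ would have zero gradient without being constant. Choose smooth functions $f_n\to f$ in $H^1(T)$. For fixed $t>0$,
\[
    \{f_n>2t\}\subseteq\{f>t\}\cup\{|f_n-f|>t\},
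\]
so the open set $\{f_n>2t\}$ has area less than $m$ when $n$ is large. It is then contained in an open set of area $m$. Thus, for small $t$ and large $n$,
\[
    \lambda_1(D)\leq\frac{\int_T|\nabla f_n|^2}{\int_T((f_n-2t)^+)^2}.
\]
Letting $n\to\infty$ and then $t\to 0$ proves the claim.

Some component of $D$ has first eigenvalue $1$. Its area is at least $m$ by the definition of $m$, so $D$ is connected and \cref{lem:shape} applies. If $D$ is simply connected, then it lifts isometrically to the plane, and $m\geq\pi j^2$ by \eqref{eq:fkks}. Otherwise, $D$ is the product of an interval of some length $b$ and a circle of length at least $2\pi$. Then $1=\lambda_1(D)=\pi^2/b^2$, so $b=\pi$ and $m\geq 2\pi^2$. Since $j^2<5.79<2\pi$, both cases contradict $m<\pi j^2$.
\end{proof}

\section{Nodal domain and inertia on a strip}
\label{sec:strip}

Let $\Omega\subset\R^2$ be open. For a rectangle or a strip $R$, define
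\[
    X_\Omega(R)=\{f\in H^1(R):f=0\text{ almost everywhere on }R\setminus\Omega\}.
\]
No condition is imposed on $\partial R$. The space $X_\Omega(R)$ is closed in $H^1(R)$. It contains $f^+$ and $f^-$ whenever it contains $f$.

\begin{lemma}
\label{lem:cell}
Let $R$ be a rectangle with sides $L$ and $\pi$, where $L>0$ is arbitrary. If $|\Omega\cap R|<\pi j^2/2$, then $n_-(Q_R;X_\Omega(R))\leq 1$.
\end{lemma}
\begin{proof}
Suppose $n_-(Q_R;X_\Omega(R))\geq 2$. Since $X_\Omega(R)\subseteq H^1(R)$, the second Neumann eigenvalue of $R$ is less than $1$. This eigenvalue is $\min\{1,\pi^2/L^2\}$, so $L>\pi$.

Let $\mu_1\leq\mu_2$ be the first two eigenvalues of the form $\int_R|\nabla f|^2$ on $X_\Omega(R)$, relative to the $L^2$-norm. Our assumption says that $\mu_2<1$. Let $u_1$ and $u_2$ be corresponding orthogonal eigenfunctions. We may take $u_1\geq 0$, because $|u_1|$ also minimizes the Rayleigh quotient.

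If $u_2$ changes sign, let $S=(f_1,f_2)=(u_2^+,u_2^-)$ be its two nodal pieces. Testing the eigenvalue equation with each piece gives
\[
    Q_R[S]=(\mu_2-1)\begin{bmatrix}\|f_1\|_2^2&0\\0&\|f_2\|_2^2\end{bmatrix}.
\]
If $u_2$ does not change sign, then orthogonality forces $u_1u_2=0$, and we let $(f_1,f_2)=(u_1,u_2)$. In both cases, $f_1,f_2\in X_\Omega(R)$ satisfy $f_1f_2=0$, $Q_R(f_1)<0$, and $Q_R(f_2)<0$.

Take $R=[0,L]\times[0,\pi]$, and extend $f_i$ by even reflection to the torus $T$ of \cref{sec:torus}. The extension lies in $H^1(T)$, and both the value of the form and the area of $\{f_i\neq 0\}$ are multiplied by $4$. By \cref{thm:torus},
\[
    |\Omega\cap R|\geq|\{f_1\neq 0\}|+|\{f_2\neq 0\}|\geq\frac{\pi j^2}{4}+\frac{\pi j^2}{4},
\]
a contradiction.
\end{proof}

\begin{theorem}
\label{thm:strip}
Let $\Omega\subset\R^2$ be a bounded open set and $\Sigma=\R\times[a,a+\pi]$. Then
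\[
    n_-(Q_\Sigma;X_\Omega(\Sigma))\leq\frac{2\,|\Omega\cap\Sigma|}{\pi j^2}.
\]
\end{theorem}
\begin{proof}
Take a list of $n\geq 1$ functions in $X_\Omega(\Sigma)$ whose congruent quotient matrix is negative definite. For a positive integer $M$, let $\Omega'$ be the union of $M$ disjoint horizontal translates of $\Omega$. The translated functions form a list $S$ of length $Mn$ in $X_{\Omega'}(\Sigma)$. The matrix $Q_\Sigma[S]$ is block diagonal and negative definite.

Put
\[
    r=\Bigl\lfloor\frac{2M|\Omega\cap\Sigma|}{\pi j^2}\Bigr\rfloor+1.
\]
Choose a rectangle of height $\pi$ in $\Sigma$ that contains $\Omega'\cap\Sigma$. Cut it by vertical lines into rectangles $R_1,\ldots,R_r$ that meet $\Omega'$ in sets of equal area. This common area is $M|\Omega\cap\Sigma|/r<\pi j^2/2$. The restrictions of the members of $S$ to $R_i$ lie in $X_{\Omega'}(R_i)$, and
\[
    Q_\Sigma[S]=Q_{R_1}[S]+\cdots+Q_{R_r}[S].
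\]
By \cref{lem:split}(1), \cref{lem:quotient}, and \cref{lem:cell},
\[
    Mn\leq\sum_{i=1}^r n_-(Q_{R_i}[S])\leq r\leq\frac{2M|\Omega\cap\Sigma|}{\pi j^2}+1.
\]
Divide by $M$ and let $M\to\infty$.
\end{proof}

The constant in \cref{thm:strip} cannot be improved.

\begin{example}
\label{ex:half}
Let $j<\rho<\pi$, and let $\Omega$ consist of $n$ disjoint disks of radius $\rho$ centered on the lower edge of $\Sigma$. The first eigenfunction of each disk restricts to a function on a half disk with Rayleigh quotient $j^2/\rho^2<1$. Hence $n_-(Q_\Sigma;X_\Omega(\Sigma))\geq n$, while $|\Omega\cap\Sigma|=n\pi\rho^2/2$. The ratio of the two sides in \cref{thm:strip} tends to $1$ as $\rho\to j$.
\end{example}

\section{Eigenvalue bound in the plane}
\label{sec:plane}

It remains to cut the plane into strips. We choose their position by \cref{lem:split}(2).

\begin{theorem}
\label{thm:main}
Let $\Omega\subset\R^2$ be a nonempty open set of finite area. Then for every $k\geq 1$,
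\[
    \lambda_k(\Omega)\,|\Omega|\geq\frac{\pi j^2}{2}\,(k+1).
\]
\end{theorem}
\begin{proof}
The left side is invariant under dilation, so it suffices to prove that $\lambda_k(\Omega)<1$ implies $|\Omega|\geq\pi j^2(k+1)/2$. By the min--max principle, there is a list $S$ of $k$ functions in $C_c^\infty(\Omega)$ such that $B=Q_{\R^2}[S]$ is negative definite. Replacing $\Omega$ by a bounded open subset that contains their supports, we may assume that $\Omega$ is bounded.

Let $B(t)=Q_{\{y<t\}}[S]$. This matrix depends continuously on $t$. It is zero when $t$ is far below $\Omega$, and it equals $B$ when $t$ is far above $\Omega$. By \cref{lem:split}(2), we may fix $t$ with
\[
    n_-(B(t))+n_-(B-B(t))\geq k+1.
\]
Let $\Sigma_i=\R\times[t+i\pi,\,t+(i+1)\pi]$ for $i\in\Z$. Then
\[
    B(t)=\sum_{i<0}Q_{\Sigma_i}[S] \text{ and } B-B(t)=\sum_{i\geq 0}Q_{\Sigma_i}[S],
\]
where only finitely many terms are nonzero. Applying \cref{lem:split}(1) to both sums, and then \cref{lem:quotient} and \cref{thm:strip} to each strip, we obtain
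\[
    k+1\leq\sum_{i\in\Z}n_-(Q_{\Sigma_i}[S])\leq\sum_{i\in\Z}\frac{2\,|\Omega\cap\Sigma_i|}{\pi j^2}=\frac{2\,|\Omega|}{\pi j^2}. \qedhere
\]
\end{proof}

Comparing with \eqref{eq:cd}, where $\omega_2/(2\pi)^2=1/(4\pi)$, gives the following.

\begin{corollary}
\label{cor:c2}
We have $C_2\leq 8/j^2<1.384$. In particular, every plane open set of finite area satisfies $\lambda_k|\Omega|>0.722\cdot 4\pi k$ for all $k$.
\end{corollary}

\begin{example}
For $k=1$, \cref{thm:main} is the Faber--Krahn inequality, with equality for a disk. For $k=3$, it equals the bound $2\pi j^2$ that $\lambda_3$ inherits from \eqref{eq:fkks}. For every $k\geq 4$, it is stronger than both \eqref{eq:fkks} and \eqref{eq:bly}. For instance, these give $\lambda_4|\Omega|\geq 36.3$ and $\lambda_{10}|\Omega|\geq 62.8$, whereas \cref{thm:main} gives $45.4$ and $99.9$. The values in \eqref{eq:polya} are about $50.3$ and $125.7$.
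\end{example}

\section{Higher dimensions}
\label{sec:higher}

\cref{lem:shape} relies on the Gauss--Bonnet theorem and is specific to the plane. In any dimension, a smaller gain comes from the Fourier argument of Li and Yau \cite{LY83} if Bessel's inequality is applied to the gradients of the eigenfunctions as well.

\begin{theorem}
\label{thm:higher}
For every $d\geq 2$ and $\theta>1$,
\[
    C_d\leq\frac{d}{2(\theta-1)}\int_0^\theta(\theta-t)\min\{1,t^{-1}\}\,t^{d/2-1}\,dt.
\]
In particular, $C_d<(1+2/d)^{d/2}$.
\end{theorem}
\begin{proof}
Dilate $\Omega$ so that $\lambda_k=1$. Let $u_1,\ldots,u_k$ be orthonormal eigenfunctions for $\lambda_1,\ldots,\lambda_k$, extended by zero. Put
\[
    \widehat u_i(\xi)=\int_\Omega u_i(z)e^{-\ii\xi\cdot z}\,dz
    \text{ and }
    F(\xi)=\sum_{i=1}^k|\widehat u_i(\xi)|^2.
\]
Bessel's inequality in $L^2(\Omega)$ gives $F(\xi)\leq|\Omega|$. The vector fields $\nabla u_i/\sqrt{\lambda_i}$ are orthonormal in $L^2(\Omega;\mathbb{C}^d)$. For $\xi\neq 0$, their inner products with $e^{\ii\xi\cdot z}\xi/|\xi|$ have absolute values $|\xi|\,|\widehat u_i(\xi)|/\sqrt{\lambda_i}$. Since $\lambda_i\leq 1$, a second use of Bessel's inequality gives $|\xi|^2F(\xi)\leq|\Omega|$. By Plancherel's theorem,
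\[
    \begin{aligned}
    (\theta-1)k\leq\sum_{i=1}^k(\theta-\lambda_i)
    &=\frac{1}{(2\pi)^d}\int_{\R^d}(\theta-|\xi|^2)F(\xi)\,d\xi\\
    &\leq\frac{|\Omega|}{(2\pi)^d}\int_{|\xi|^2<\theta}(\theta-|\xi|^2)\min\{1,|\xi|^{-2}\}\,d\xi.
    \end{aligned}
\]
The substitution $t=|\xi|^2$ yields the first assertion.

Now take $\theta=1+2/d$. If $\min\{1,t^{-1}\}$ is replaced by $1$, the bound becomes $(1+2/d)^{d/2}$. The replacement strictly increases the integrand for $1<t<\theta$, which proves the second assertion.
\end{proof}

\begin{example}
For $d=3$ and $\theta=1.8$, \cref{thm:higher} gives $C_3<2.04$, while the right side of \eqref{eq:bly} is about $2.15$. For $d=2$, the best choice is $\theta\approx 2.36$ and gives $C_2<1.86$. Thus the nodal domain argument of \cref{cor:c2} is much stronger in the plane.
\end{example}

\section{Concluding remarks}
\label{sec:conclusion}

We have shown that the Berezin--Li--Yau bound \eqref{eq:bly} is not optimal in any dimension, and that $1\leq C_2\leq 8/j^2$. Congruent quotient matrices enter the planar proof three times: to split the inertia among strips and rectangles, to convert two negative directions into two nodal pieces, and to identify the optimal sets on a torus. The passage from an eigenfunction to its positive and negative parts has no magnetic counterpart, which is consistent with \cite{FLW09}.

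By \cref{ex:half}, a better constant cannot come from estimating each strip separately by its area. The half disks in that example, however, must sit exactly on the edges of the strips, and we have used the freedom to move the strips only to gain a single negative direction. Can averaging over their position and direction raise the constant $\pi j^2/2$? For $k=3$, \cref{thm:main} falls short of \eqref{eq:polya} by less than four percent, so a quantitative version of \cref{lem:cell} might decide this case. It would also be interesting to have a version of \cref{thm:strip} in higher dimensions.

\end{document}
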